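# Universality in the matrix model on macroscopic intervals, and the maximum of the characteristic polynomial

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the Hermitian matrix model with a real analytic regular potential and any number of cuts. We prove a universality theorem for all the eigenvalues in a compact part of the bulk at once. This part may contain all but an arbitrarily small fraction of the spectrum. After unfolding, and up to an arbitrarily small error in total variation, these eigenvalues are distributed as those of a Haar unitary matrix, reweighted by a polynomial in its determinant and finitely many traces. It follows that their law and the law of the sine process are mutually contiguous. On a set containing $L$ eigenvalues on average, the two laws are at distance $O(L/N)$. The proof combines the Riemann-Hilbert asymptotics of orthogonal polynomials with a polynomial approximation of the correlation kernel. As an application, we prove that the maximum of the centered logarithm of the characteristic polynomial is $\log N-\frac34\log\log N$ plus a tight term, whose limits in law are randomly shifted Gumbel variables. For the Gaussian ensemble this is the behavior predicted by Fyodorov and Simm.

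## Contents

1. Introduction and statement of the main theorem
2. The maximum of the characteristic polynomial in the matrix model
3. The Riemann-Hilbert problem and the correlation kernel
4. Perturbations of determinantal processes
5. Proof of the main theorem: Approximation of the kernel

Appendix A. Proof of Lemma 2.1
Appendix B. Proof of Lemma 2.2
Appendix C. Proof of Lemma 2.3

## 1. Introduction and statement of the main theorem

Dyson's universality conjecture is usually stated for a bounded number of neighboring eigenvalues of a large random matrix. It says that their correlations tend to those of the sine process, whatever the potential. Bleher and Its [BI] derived this for the double-well quartic potential, together with the Airy limit at the edges, from semiclassical asymptotics of orthogonal polynomials. Large classes of potentials were treated by Pastur and Shcherbina [PS] and by Deift, Kriecherbauer, McLaughlin, Venakides and Zhou [DKMVZ]. The result was later extended to $\beta$-ensembles (see [BEY]).

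Many questions, however, involve a positive fraction of all the eigenvalues. Examples are the largest gap, the largest deviation of an eigenvalue from its expected place, and the maximum of the characteristic polynomial. A local limit theorem does not answer them, and each has needed its own analysis. They are often much better understood for the circular unitary ensemble (CUE). In this paper we prove a form of universality that holds on the scale of the whole spectrum and carries such results from the CUE to the matrix model.

Let $V$ be real analytic on $\mathbb R$, with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. The eigenvalues of the matrix model have the joint density

$$
Z_N^{-1}\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_{i=1}^N e^{-NV(\lambda_i)}. \tag{1.1}
$$

The equilibrium measure $\mu$ has a density $\rho$ supported on $\Sigma=\bigcup_{j=1}^q[a_j,b_j]$. We assume that $V$ is *regular*: $\rho$ is positive inside $\Sigma$ and vanishes like a square root at the endpoints, and the variational inequality is strict outside $\Sigma$. This includes the Gaussian potential and the two-cut potentials of [BI]. Put

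$$
F(x)=\mu((-\infty,x]),\qquad \alpha_N=\big(N\mu([a_{j+1},b_q])\big)_{j=1}^{q-1}\in(\mathbb R/\mathbb Z)^{q-1}. \tag{1.2}
$$

For $q=1$ the condition "$\alpha_N$ converges" is empty.

A *bulk set* is a finite union $I$ of closed intervals in the interior of $\Sigma$. Its image $J=F(I)\subset(0,1)$ can have length arbitrarily close to $1$. We compare three laws of finite configurations in $J$:

- $\mathbf P^V_N$, the law of the unfolded eigenvalues $F(\lambda_i)$ that lie in $J$;
- $\mathbf P^C_N$, the law of the points $u_i\in J$, where $e^{2\pi iu_i}$ are the eigenvalues of a Haar distributed matrix $U\in U(N)$;
- $\mathbf P^{\sin}_N$, the restriction to $J$ of the determinantal process with kernel $\frac{\sin\pi N(u-v)}{\pi(u-v)}$.

For a function $W$ on $U(N)$, let $\mathbf P^{C,W}_N$ be the complex measure obtained in the same way as $\mathbf P^C_N$ from $W(U)\,dU$. The norm of a measure is its total variation. Two sequences of laws are *mutually contiguous* if events whose probabilities tend to zero under either sequence also do so under the other.

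**THEOREM 1.1.** *Let $V$ be regular and let $I$ be a bulk set. There are constants $C,c>0$ such that the following holds for all large $N$.*

*(i) For every integer $1\le p\le N/2$ there is a function $W_{N,p}$ on $U(N)$ with*

$$
\big\|\mathbf P^V_N-\mathbf P_N^{C,W_{N,p}}\big\|\le Ce^{-cp},\qquad \int|W_{N,p}|^2\,dU\le e^{Cp^2}. \tag{1.3}
$$

*It is a polynomial in $\det(-U)^{\pm1}$ and $\operatorname{Tr}U^{\pm k}$, $k\le 2p$, of degree bounded in terms of $p$. For fixed $p$, its coefficients converge along every sequence of $N$ on which $\alpha_N$ converges.*

*(ii) The sequences $\mathbf P^V_N$, $\mathbf P^C_N$ and $\mathbf P^{\sin}_N$ are mutually contiguous.*

*(iii) The restrictions of $\mathbf P^V_N$ and $\mathbf P^{\sin}_N$ to a Borel set $B\subset J$ are at distance at most $C|B|$.*

*(iv) Let $b$ be a right endpoint of $\Sigma$. Let $\xi$ be the analytic coordinate near $b$ that is negative for $x<b$ and satisfies $\frac2{3\pi}(-\xi(x))^{3/2}=\mu([x,b])$ there. For all small $\delta>0$, the law of the points $N^{2/3}\xi(\lambda_i)$ with $|\xi(\lambda_i)|\le\delta$ is within $C\sqrt\delta$ of the Airy process restricted to $[-\delta N^{2/3},\delta N^{2/3}]$. The same holds, by reflection, at a left endpoint.*

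Parts (iii) and (iv) say that the sine and Airy limits hold for every statistic of a window containing $o(N)$ eigenvalues. This range cannot be enlarged. For example, let $\Sigma=[-2,2]$. Smooth linear statistics are then asymptotically Gaussian under $\mathbf P^V_N$ (see [J2]) and under $\mathbf P^{\sin}_N$. Off the diagonal, their covariance kernels are $-1/(2\pi^2)$ times

$$
\frac{4-xy}{(x-y)^2\sqrt{(4-x^2)(4-y^2)}}\qquad\text{and}\qquad\frac{\rho(x)\rho(y)}{(F(x)-F(y))^2},
$$

respectively. These analytic functions behave differently as $x\to2$, so they do not agree on any interval.

Parts (i) and (ii) describe what replaces convergence for a positive fraction of the spectrum. The potential enters only through a weight that depends on macroscopic fluctuations. Every statistic of $J$ that is tight for the CUE is tight for the matrix model.

Our application concerns the field

$$
X_N(z)=\sum_{i=1}^N\log|z-\lambda_i|-N\int\log|z-y|\,d\mu(y). \tag{1.4}
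$$

Put $M_N=\max_{x\in\mathbb R}X_N(x)$, and $m_n=\log n-\frac34\log\log n$ for real $n\ge3$.

**THEOREM 1.2.** *For every regular $V$, the sequence $M_N-m_N$ is tight. Along every sequence on which $\alpha_N$ converges, and in particular along all $N$ when $q=1$,*

$$
\mathbf P(M_N-m_N\le x)\to\mathbf E\exp\big(-\mathcal Z e^{-2x}\big),\qquad x\in\mathbb R, \tag{1.5}
$$

*for a random variable $\mathcal Z$ with $0<\mathcal Z<\infty$ almost surely.*

The corresponding statement for the CUE was conjectured by Fyodorov, Hiary and Keating [FHK]. The leading term was found in [ABB], tightness was proved by Chhaibi, Madaule and Najnudel [CMN], and convergence in law by Paquette and Zeitouni [PZ]. The limit was recently identified in [LNPZ].

For the Gaussian unitary ensemble the conjecture is due to Fyodorov and Simm [FS], who center (1.4) by its expectation. The results for Hermitian models known to us determine the leading term $\log N$; see [LP], [BLZ], and [CFLW] for the counting function. Theorem 1.2 gives the second term and the limit law. Its proof uses [CMN] and [PZ] as inputs. We do not identify the law of $\mathcal Z$, for which [FS] predicts a formula, and our method is limited to $\beta=2$.

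The closest precursors of Theorem 1.1 are the change of variables of Shcherbina [Sh] and the transport maps of Bekerman, Figalli and Guionnet [BFG]. They compare a one-cut model with the Gaussian one over the whole spectrum. They do not reach the CUE or the sine process, because a smooth change of variables cannot remove the edges. Correlation kernels have been compared on growing windows, for particular statistics, in [BB], [MM] and [La]; see also [Ch] for the largest gaps. Parts (iii) and (iv) are short steps in that direction. The main content of the theorem is in (i) and (ii).

The idea of the proof is as follows. In the bulk, the unfolded kernel differs from the CUE kernel by analytic amplitudes multiplied by the waves $e^{\pm i\pi Nu}$, whose frequencies are the two ends of the occupied band. Since $J$ is a proper part of the circle, Runge's theorem lets us approximate these amplitudes using only occupied modes in one variable and only empty modes in the other. The result is a biorthogonal ensemble with an explicit density with respect to the CUE. Such a trace norm comparison of free fermion states goes back to Powers and Størmer [PoS]. The formula for the density is an instance of the boson-fermion correspondence.

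In Section 2 we derive Theorem 1.2 from Theorem 1.1 and three lemmas, which are proved in the appendices. Section 3 extracts the structure of the kernel from the Riemann-Hilbert problem. Section 4 contains two lemmas on determinantal processes. Theorem 1.1 is proved in Section 5.

## 2. The maximum of the characteristic polynomial in the matrix model

For the CUE put $X^C(u)=\sum_i\log|2\sin\pi(u-u_i)|$. For a continuous function $\phi\ge0$ on $\mathbb R/\mathbb Z$ put

$$
\mathcal H_N(\phi)=\max_u\phi(u)\,e^{X^C(u)-m_N}.
$$

We use two known results.

**(A)** [CMN] *The family $\max X^C-m_N$, $N\ge3$, is tight.*

**(B)** [PZ] *There is a finite random measure $\mathcal D$ without atoms such that $\mathbf P(\mathcal H_N(\phi)\le1)\to\mathbf E\exp(-\int\phi^2\,d\mathcal D)$ for every $\phi$.*

Statement (B) is the description of the extremal process in [PZ], keeping only the positions and heights of the peaks.

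Applied to maxima of finitely many functions, (B) shows that the finite-dimensional laws of $\mathcal H_N$ converge to those of

$$
\mathcal H(\phi)=\max\{\phi(u)r:(u,r)\in\mathcal N\}.
$$

Here, given $\mathcal D$, the set $\mathcal N$ is a Poisson process of intensity $\mathcal D(du)\,2r^{-3}dr$. Since $\mathcal D$ has no atoms, $\mathcal H$ determines $\mathcal N$. The law of large numbers gives

$$
\mathcal D(A)=\lim_{s\to0}s^2\,\#\{(u,r)\in\mathcal N:u\in A,\ r>s\}, \tag{2.1}
$$

so $\mathcal D$ is a measurable function of $\mathcal H$.

**LEMMA 2.1.** *(a) Almost surely, $\mathcal D$ gives positive mass to every arc.*

*(b) The triple $\big(\mathcal H_N,(\operatorname{Tr}U^k)_{k\ge1},\det(-U)\big)$ converges in law to a triple $(\mathcal H,Z,\zeta)$. Given $(\mathcal D,Z,\zeta)$, the set $\mathcal N$ is still Poisson with intensity $\mathcal D(du)\,2r^{-3}dr$.*

For the matrix model write $\Lambda_N(f)=\sum f(\lambda_i)-N\int f\,d\mu$. Fix a bulk set $I_0$, and let $J_0=F(I_0)$. Choose a smooth function $\chi$ that equals $1$ near $J_0$ and is supported in the image of a larger bulk set. For a configuration $\{u_i\}$ put

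$$
X^\chi(u)=\sum_i\chi(u_i)\log|2\sin\pi(u-u_i)|-N\int_0^1\chi(v)\log|2\sin\pi(u-v)|\,dv .
$$

For $u=F(x)$ near $J_0$ and $u_i=F(\lambda_i)$ we have

$$
X_N(x)=X^\chi(u)+\Lambda_N(f_u),\qquad f_u(y)=\log|x-y|-\chi(F(y))\log|2\sin\pi(u-F(y))|. \tag{2.2}
$$

The function $f_u(y)$ is smooth in both variables. The next lemma says that $\Lambda_N(f_u)$ can be read off from the bulk.

**LEMMA 2.2.** *Let $\alpha_N$ converge and let $\varepsilon>0$. There are a smooth function $\kappa$ supported in a bulk set and a continuous function $b$ on $J_0$ such that*

$$
\limsup_N\mathbf P\Big(\sup_{u\in J_0}|\Lambda_N(f_u)-\Lambda_N(\kappa f_u)-b(u)|>\varepsilon\Big)\le\varepsilon .
$$

Let $d(z)$ be the minimum of $1$ and the distance from $z$ to the endpoints of $\Sigma$.

**LEMMA 2.3.** *For every $K$,*

$$
\lim_{\delta\to0}\limsup_N\mathbf P\Big(\max_{x\in\Sigma,\ d(x)\le\delta}X_N(x)>m_N-K\Big)=0 .
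$$

*Proof of Theorem* 1.2. Let $\alpha_N$ converge. Fix a nonzero continuous function $0\le\phi_0\le1$ supported in $J_0$. With $\kappa$ and $b$ from Lemma 2.2, put

$$
\tilde X(u)=X^\chi(u)+\Lambda_N(\kappa f_u)+b(u),\qquad \tilde{\mathcal H}_N(\phi)=\max\phi\, e^{\tilde X-m_N},
$$

for $\phi$ supported in $J_0$. These are functions of the unfolded eigenvalues in the image $J$ of a bulk set. We may therefore evaluate them on the CUE as well.

For the CUE, $\tilde X=X^C+\Delta_N$ on $J_0$. Here $\Delta_N(u)-b(u)$ is a centered linear statistic whose test function is smooth in both variables. Expand this test function in a Fourier series and use $\mathbf E|\operatorname{Tr}U^k|^2\le k$. We find that $\Delta_N$ converges in law in $C(J_0)$, jointly with the triple of Lemma 2.1, to a function $\Delta$ determined by $Z$. Hence $\tilde{\mathcal H}_N$ converges to $\tilde{\mathcal H}(\phi)=\mathcal H(e^\Delta\phi)$.

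We regard $\tilde{\mathcal H}_N$ as a random sequence by evaluating it on a countable dense set of functions that contains $\phi_0$. For fixed $p$, the weights $W_{N,p}$ are bounded in $L^2$, and they converge jointly with the triple to a polynomial $W_p(Z,\zeta)$. So the image of $\mathbf P^{C,W_{N,p}}_N$ under $\tilde{\mathcal H}_N$ converges weakly to a complex measure $Q_p$, the image of $W_p\,d\mathbf P$ under $\tilde{\mathcal H}$. By (1.3), the law of $\tilde{\mathcal H}_N$ under $\mathbf P^V_N$ then converges to a probability law $Q$, with $\|Q-Q_p\|\le Ce^{-cp}$.

Put $\mathcal Z=\int\phi_0^2e^{2\Delta}d\mathcal D$. By (2.1) it is a measurable function of $\tilde{\mathcal H}$. By Lemma 2.1(b),

$$
Q_p\big(\tilde{\mathcal H}(\phi_0)\le e^x\big)=\int\exp(-\mathcal Ze^{-2x})\,dQ_p .
$$

Letting $p\to\infty$ gives the same identity for $Q$. Every null set for the CUE limit is $Q$-null, so $0<\mathcal Z<\infty$ holds $Q$-almost surely, by Lemma 2.1(a). Thus, in the matrix model, $\log\tilde{\mathcal H}_N(\phi_0)$ has a limit law of the form (1.5).

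Now let $\varepsilon\to0$ in Lemma 2.2. By (2.2), the variables

$$
\max_{x\in I_0}\big(X_N(x)+\log\phi_0(F(x))\big)-m_N \tag{2.3}
$$

are tight and converge in law. Their limit is again of the form (1.5), by the continuity theorem for Laplace transforms.

The function $X_N$ is subharmonic outside $\Sigma$, including at infinity, so $M_N$ is attained on $\Sigma$. The tightness of (2.3) for one choice of $\phi_0$ bounds $M_N-m_N$ from below in probability. Next take $I_0$ and $\phi_0$ so that $\phi_0(F(x))=1$ for $x\in\Sigma$ with $d(x)\ge\delta$. By Lemma 2.3, the variable (2.3) then equals $M_N-m_N$ with a probability whose lower limit tends to $1$ as $\delta\to0$. This proves (1.5). Tightness of the whole sequence follows because the torus containing $\alpha_N$ is compact. ∎

## 3. The Riemann-Hilbert problem and the correlation kernel

Let $P_n$ be the monic orthogonal polynomials for the weight $e^{-NV}$, let $h_n$ be their squared norms, and put $\psi_n=h_n^{-1/2}P_ne^{-NV/2}$. The eigenvalues form a determinantal process with the projection kernel $K_N(x,y)=\sum_{n<N}\psi_n(x)\psi_n(y)$.

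Let $Y$ be the solution of the Riemann-Hilbert problem of Fokas, Its and Kitaev [FIK], with first column $(P_N,-2\pi ih_{N-1}^{-1}P_{N-1})^T$. Then

$$
K_N(x,y)=e^{-N(V(x)+V(y))/2}\,\frac{\big(Y_+(y)^{-1}Y_+(x)\big)_{21}}{2\pi i(x-y)},\qquad \mathbf E\sum_i\frac1{z-\lambda_i}=(Y^{-1}Y')_{11}(z). \tag{3.1}
$$

Put $g(z)=\int\log(z-y)\,d\mu(y)$ and $\varphi=V-2g+\ell$, where the constant $\ell$ makes $\varphi_+=2\pi i(F-1)$ on $\Sigma$. Let $\sigma_3=\operatorname{diag}(1,-1)$. In the upper half-plane define $T$ and $S$ by

$$
Y=e^{N\ell\sigma_3/2}\,T\,e^{N(g-\ell/2)\sigma_3},\qquad T=S\begin{pmatrix}1&0\\ e^{N\varphi}&1\end{pmatrix}. \tag{3.2}
$$

The second relation is used in a thin lens above $\Sigma$, where $\operatorname{Re}\varphi\le0$. Outside the lens, $T=S$.

We need the following facts from the steepest descent analysis in [DKMVZ]. For the quartic potential, compare [BI, Section 7].

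**(RH1)** For each $\delta>0$, on the set $d(z)\ge\delta$ we have $S=R\,\Psi(z;\alpha_N)$, where $R-I$ and $R'$ are $O(1/N)$. The theta-function parametrix $\Psi$ has determinant $1$, is continuous in $\alpha$, and is $O(d(z)^{-1/4})$. These functions continue analytically from the lens across the interior of $\Sigma$, with the same estimates.

**(RH2)** In a fixed disc about an endpoint,

$$
\Psi=E\,\xi^{-\sigma_3/4}\Psi_0,\qquad S=\tilde E\,\xi^{-\sigma_3/4}\mathcal A(N^{2/3}\xi).
$$

The matrices $E,\tilde E$ are analytic in the disc, and $\Psi_0$ is constant. All three are uniformly bounded together with their inverses. The matrix $\mathcal A$ is built from Airy functions. Its branch in the lens continues across $\Sigma$, and in a sector around $\Sigma$ it is bounded together with its inverse when $|N^{2/3}\xi|$ is bounded below.

**(RH3)** In the whole upper half-plane $T=O(d(z)^{-1/4})$. The numbers $h_Ne^{-N\ell}$ and $h_{N-1}e^{-N\ell}$ are bounded above and below. Near a right endpoint,

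$$
K_N(x,y)=\frac{\det[\hat E(x)A(x),\,\hat E(y)A(y)]}{x-y},\qquad A=\begin{pmatrix}N^{1/6}\operatorname{Ai}(N^{2/3}\xi)\\ N^{-1/6}\operatorname{Ai}'(N^{2/3}\xi)\end{pmatrix}, \tag{3.3}
$$

where $\hat E$ is analytic and uniformly bounded, and $\det\hat E=1$.

Near an endpoint, (RH2) shows that $S(y)^{-1}S(x)$ and $\Psi(y)^{-1}\Psi(x)$ are equal, up to bounded factors on both sides, to matrices of the form

$$
\xi(y)^{\sigma_3/4}\big(I+O(|x-y|)\big)\xi(x)^{-\sigma_3/4}.
$$

This has two consequences. First, $S(y)^{-1}S(x)$ is uniformly bounded for $x,y$ in a disc of radius $c\,d(x_0)$ about any point $x_0\in\Sigma$ with $d(x_0)\ge N^{-2/3}$. Second, for all $x,y$ inside $\Sigma$,

$$
\|\Psi_+(y)^{-1}\Psi_+(x)\|^2\le C\,\frac{d(x)+d(y)+(x-y)^2}{\sqrt{d(x)d(y)}}. \tag{3.4}
$$

Let $J\subset(0,1)$ be a finite union of closed intervals, and let $\mathcal U$ be a complex neighborhood of $J$. We say that a kernel on $J$ is of *type $n$* if

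$$
K(u,v)=\frac{\sin\pi n(u-v)}{\pi(u-v)}+\sum_{a,b=\pm1}e^{i\pi n(au-bv)}\sigma_{ab}(u,v), \tag{3.5}
$$

where the amplitudes $\sigma_{ab}$ are analytic and bounded on $\mathcal U\times\mathcal U$. Constants associated with such a kernel depend only on $J$, $\mathcal U$ and the bound on the amplitudes. The CUE kernel $\frac{\sin\pi N(u-v)}{\sin\pi(u-v)}$ is of type $N$ on every such $J$, uniformly in $N$.

Let $\tilde K_N(u,v)=K_N(x,y)/\sqrt{\rho(x)\rho(y)}$, with $u=F(x)$ and $v=F(y)$, be the unfolded kernel.

**PROPOSITION 3.1.** *(a) On the image of a bulk set, $\tilde K_N$ is of type $N$, uniformly in $N$. Its amplitudes converge uniformly when $\alpha_N$ converges.*

*(b) There is $c>0$ with the following property. Let $x_0\in\Sigma$, $d(x_0)\ge N^{-2/3}$, and $r=c\,d(x_0)^{3/2}$. Map $[F(x_0)-r,F(x_0)+r]$ affinely onto $[\frac14,\frac34]$. Then $\tilde K_N$ becomes a kernel of type $4rN$, uniformly in $N$ and $x_0$.*

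*Proof.* Substituting (3.2) into (3.1) gives

$$
\tilde K_N(u,v)=\frac{1}{2\pi i(u-v)}\,\big(-e^{i\pi Nv},\ e^{-i\pi Nv}\big)\,B(u,v)\begin{pmatrix}e^{-i\pi Nu}\\ e^{i\pi Nu}\end{pmatrix}, \tag{3.6}
$$

where

$$
B(u,v)=\frac{u-v}{(x-y)\sqrt{\rho(x)\rho(y)}}\;S(y)^{-1}S(x).
$$

The matrix $B$ is analytic and $B(u,u)=I$. Replacing $B$ by $I$ in (3.6) gives the sine kernel. So the amplitudes are, up to signs, the entries of $(B-I)/(2\pi i(u-v))$. Part (a) follows from (RH1) and Cauchy's estimates.

For (b), note that $F$ continues to a conformal map of uniformly bounded distortion on a disc about $x_0$ whose radius is a small multiple of $d(x_0)$. On this disc $|F'|\asymp d(x_0)^{1/2}$, and $B$ is uniformly bounded. If $c$ is small, the image contains the disc of radius $4r$ about $F(x_0)$. Rescaling and applying Cauchy's estimates proves (b). ∎

## 4. Perturbations of determinantal processes

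We write $\|\cdot\|_1$ for the trace norm, and $f\otimes g$ for the operator $h\mapsto\langle h,g\rangle f$.

By Cauchy's formula, an analytic kernel is a superposition of kernels of rank one. Hence, if $\sigma$ is analytic on $\mathcal U\times\mathcal U$ and $f,g\in L^2(J)$, then

$$
\big\|f(u)\sigma(u,v)\overline{g(v)}\big\|_1\le C\sup|\sigma|\,\|f\|_2\|g\|_2. \tag{4.1}
$$

The same holds for kernels between two different sets. If the sets are intervals and the neighborhoods are concentric discs of twice their size, then $C$ is an absolute constant.

We shall need kernels that are not Hermitian.

**LEMMA 4.1.** *For every trace class operator $K$ on $L^2(J)$ there is a unique complex measure $\nu_K$ on finite configurations such that*

$$
\int\prod_i\phi(u_i)\,d\nu_K=\det\big(1+(\phi-1)K\big)\qquad\text{whenever }|\phi|\le1 .
$$

*It is continuous in total variation as a function of $K$ in trace norm. If $0\le K\le1$, then $\nu_K$ is the determinantal process with kernel $K$, and for every trace class $L$,*

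$$
\|\nu_{K+L}-\nu_K\|\le e^{4\|L\|_1}-1. \tag{4.2}
$$

*Proof.* We work in the Fock space $\bigoplus_k\Lambda^kL^2(J)$. For a contraction $A$ let $\Gamma(A)=\bigoplus_k\Lambda^kA$. Let $a^*(f)$ be exterior multiplication by $f$, and let $a(f)$ be its adjoint. Both have norm $\|f\|$.

Say that a trace class operator $\varrho$ *represents* $K$ if

$$
\operatorname{tr}\varrho\,\Gamma(A)=\det(1+(A-1)K)\qquad\text{for all contractions }A.
$$

Functions of the configuration act on the Fock space by multiplication. Pairing them with $\varrho$ defines the measure $\nu_K$, with $\|\nu_K\|\le\|\varrho\|_1$. It is unique because it is determined by its generating functional.

If $0\le K\le1$, select the eigenvectors of $K$ independently, with probabilities equal to their eigenvalues. The expected projection onto their exterior product represents $K$ and has trace norm $1$.

Suppose that $\varrho$ represents $K$. Define $\varrho'$ by

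$$
\operatorname{tr}\varrho'B=\operatorname{tr}\varrho\,\big(a(g)X+Xa(g)\big),\qquad X=Ba^*(f)-a^*(f)B .
$$

Then $\|\varrho'\|_1\le4\|f\|\|g\|\|\varrho\|_1$. We claim that $\varrho+\varrho'$ represents $K+f\otimes g$.

Take $B=\Gamma(A)$ with $\|A\|<1$, and put $h=(A-1)f$ and $k=(A-1)^*g$. Then $X=a^*(h)\Gamma(A)$. The anticommutation relation and the identity $a(g)\Gamma(A)=\Gamma(A)a(A^*g)$ give

$$
a(g)X+Xa(g)=\langle h,g\rangle\Gamma(A)-a^*(h)\Gamma(A)a(k).
$$

The operator $a^*(h)\Gamma(A)a(k)$ is the derivative of $\Gamma(A+t\,h\otimes k)$ at $t=0$. Put $G=1+(A-1)K$. When $G$ is invertible, we obtain

$$
\operatorname{tr}\varrho'\Gamma(A)=\det G\,\big(\langle h,g\rangle-\langle KG^{-1}h,k\rangle\big)=\det G\,\langle G^{-1}h,g\rangle=\det(G+h\otimes g)-\det G .
$$

The equality of the first and last terms extends to all contractions, by analyticity in $A$ and then by continuity. This proves the claim.

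Apply the claim successively to the terms of the singular value decomposition of $L$. We obtain an operator that represents $K+L$ and lies within $(e^{4\|L\|_1}-1)\|\varrho\|_1$ of $\varrho$. Existence follows by starting from $K=0$. Continuity and (4.2) follow from the same bound. ∎

**LEMMA 4.2.** *Let $\Pi$ be a locally trace class orthogonal projection on $L^2(\mathbb R)$, and let $L=(1-\Pi)L\Pi$ have finite rank. Let $\nu_\Pi$ and $\nu_{\Pi+L}$ be the measures associated with the compressions to $J$. Then for every event $A$,*

$$
|\nu_{\Pi+L}(A)|\le\det(1+L^*L)^{1/2}\,\nu_\Pi(A)^{1/2}. \tag{4.3}
$$

*Suppose that $\Pi$ has finite rank, and let $(e_j)$ be an orthonormal basis of its range. Then $\nu_{\Pi+L}$ is obtained by weighting the whole process with kernel $\Pi$ by*

$$
W=\frac{\det\big[(e_j+Le_j)(u_i)\big]}{\det\big[e_j(u_i)\big]} \tag{4.4}
$$

*and restricting to $J$. Moreover, $\mathbf E|W|^2\le\det(1+L^*L)$.*

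*Proof.* Let $\Pi$ have rank $N$ and put $f_j=e_j+Le_j$. Then $\langle f_i,e_j\rangle=\delta_{ij}$ and $\Pi+L=\sum f_j\otimes e_j$. By Andréief's identity, the measure

$$
\frac1{N!}\det[f_j(u_i)]\,\overline{\det[e_j(u_i)]}\,du
$$

has the generating functional $\det[\langle\phi f_i,e_j\rangle]=\det(1+(\phi-1)(\Pi+L))$. This proves (4.4). The same identity gives $\mathbf E|W|^2\le\det[\langle f_i,f_j\rangle]=\det(1+L^*L)$. Now (4.3) is the Cauchy-Schwarz inequality.

In general, choose finite rank projections increasing to $\Pi$ whose ranges contain the range of $L^*$. Their compressions to $J$ converge in trace norm, and Lemma 4.1 allows us to pass to the limit in (4.3). ∎

## 5. Proof of the main theorem: Approximation of the kernel

**PROPOSITION 5.1.** *Let $K$ be a kernel of type $n$ on $J$ with $0\le K\le1$. Let $\Pi$ be either the sine projection of density $n$ on $L^2(\mathbb R)$ or, for integer $n$, the CUE projection on $L^2(0,1)$. For every integer $1\le p\le n/2$ there is an operator $L=(1-\Pi)L\Pi$ of rank at most $2p$ such that*

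$$
\|L\|\le e^{Cp},\qquad \|K-1_J(\Pi+L)1_J\|_1\le Ce^{-cp}. \tag{5.1}
$$

*Consequently, for every event $A$,*

$$
\nu_K(A)\le Ce^{-cp}+e^{Cp^2}\nu_\Pi(A)^{1/2}. \tag{5.2}
$$

*Proof.* In the CUE case put $w=1$ on $(0,1)$. In the sine case put

$$
w(u)=\frac{\sin\pi(u-\frac12)}{\pi(u-\frac12)},
$$

which has its spectrum in $[-\frac12,\frac12]$. In both cases $\|w\|_2=1$, and $w$ is analytic and nonzero near $J$.

For $a=\pm1$ and $0\le k<p$ define

$$
h_{a,k}(u)=w(u)e^{i\pi a(n+2k+1)u},\qquad g_{a,k}(u)=w(u)e^{i\pi a(n-2k-1)u}.
$$

These functions are orthonormal. The $g_{a,k}$ lie in the range of $\Pi$, and the $h_{a,k}$ are orthogonal to it. We take

$$
L=\sum_{a,b=\pm1}\ \sum_{k,l<p}c^{ab}_{kl}\;h_{a,k}\otimes g_{b,l}. \tag{5.3}
$$

On $J$ we have $K-\Pi=\sum e^{i\pi n(au-bv)}\sigma_{ab}(u,v)$, with bounded analytic amplitudes. Comparing this with (5.3), we see that we must approximate

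$$
\frac{\sigma_{ab}(u,v)}{w(u)w(v)e^{i\pi(au+bv)}}\qquad\text{by}\qquad\sum_{k,l<p}c^{ab}_{kl}z^kz'^{\,l},\qquad z=e^{2\pi iau},\quad z'=e^{2\pi ibv}. \tag{5.4}
$$

Shrink $\mathcal U$ so that the maps $u\mapsto e^{\pm2\pi iu}$ are injective on it and $1/w$ is bounded on it. The image of $J$ is a proper closed subset of the unit circle. It therefore has a compact neighborhood $\mathcal K$, inside the image of $\mathcal U$, with connected complement.

By the Bernstein-Walsh theorem [W], interpolation at Fekete points gives linear operators $\mathcal I_p$ into the polynomials of degree less than $p$, such that

$$
\sup_{\mathcal K}|f-\mathcal I_pf|\le Ce^{-cp}\sup|f|
$$

for bounded analytic $f$ on the image of $\mathcal U$. Since $\mathcal K$ contains a disc, the coefficients of $\mathcal I_pf$ are at most $e^{Cp}\sup|f|$.

Apply $\mathcal I_p$ in each variable to the left side of (5.4), and use the result to define $c^{ab}_{kl}$. The error is at most $Ce^{-cp}$ on a fixed complex neighborhood of $J\times J$. Hence (4.1) gives (5.1). Finally, $\det(1+L^*L)\le(1+\|L\|^2)^{2p}\le e^{Cp^2}$, and (5.2) follows from (4.2) and (4.3). ∎

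*Proof of Theorem* 1.1(i). Apply Proposition 5.1 to $\tilde K_N$ and the CUE projection. Lemmas 4.1 and 4.2 give (1.3), with $W_{N,p}$ defined by (4.4). The coefficients $c^{ab}_{kl}$ depend linearly and continuously on the amplitudes. By Proposition 3.1(a), they converge when $\alpha_N$ converges. It remains to compute $W_{N,p}$.

Put $z=e^{2\pi iu}$ and $e_j(u)=e^{-i\pi(N-1)u}z^j$. The range of $\Pi$ is spanned by the $e_j$ with $0\le j<N$. The operator $L$ vanishes on these vectors, except for

$$
j\in\mathcal J=\{0,\dots,p-1\}\cup\{N-p,\dots,N-1\}.
$$

For $j\in\mathcal J$ we have $Le_j=\sum_lc_{jl}e_l$, where $l$ runs over $\{-p,\dots,-1\}\cup\{N,\dots,N+p-1\}$.

Let $\sum_{j=0}^{N-1}w_{lj}z^j$ be the remainder of $z^l$ modulo $\det(z-U)$. It agrees with $z^l$ at the eigenvalues. Hence

$$
W_{N,p}=\det\Big[\delta_{jj'}+\sum_lc_{jl}w_{lj'}\Big]_{j,j'\in\mathcal J}. \tag{5.5}
$$

For $l\ge N$ and $j'\in\mathcal J$, long division expresses $w_{lj'}$ as a polynomial in the $2p$ highest and the $p$ lowest coefficients of $\det(z-U)$. This polynomial does not depend on $N$ when the indices are counted from the ends. The highest coefficients are polynomials in the $\operatorname{Tr}U^k$, by Newton's identities. The lowest ones are $\det(-U)$ times polynomials in the $\operatorname{Tr}U^{-k}$. The case $l<0$ follows by replacing $z$ and $U$ with their inverses. This proves (i).

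*Proof of Theorem* 1.1(ii). In (5.2) let $N\to\infty$ and then $p\to\infty$. This shows that $\mathbf P^V_N$ is contiguous to $\mathbf P^C_N$, and that $\mathbf P^C_N$ is contiguous to $\mathbf P^{\sin}_N$. It remains to show that $\mathbf P^V_N(A_N)\to0$ implies $\mathbf P^{\sin}_N(A_N)\to0$. We may pass to a subsequence on which $\alpha_N$ converges.

Define $\iota_N:L^2(J;\mathbb C^2)\to L^2(J)$ by $\iota_Nf=\sum_ae^{i\pi aNu}f_a$. Then $\tilde K_N$ is the sine kernel plus $\iota_N\sigma_N\iota_N^*$, where $\sigma_N$ is the matrix kernel formed by the amplitudes. By Proposition 3.1(a) and (4.1), $\sigma_N\to\sigma$ in trace norm.

Let $\Pi_0$ be the compression to $J$ of the projection that keeps the negative frequencies of $f_{+1}$ and the positive frequencies of $f_{-1}$. Put $D=\Pi_0+\sigma$. By Plancherel's theorem and the Riemann-Lebesgue lemma, for every $f$,

$$
\|\iota_Nf\|\to\|f\|,\qquad\|\tilde K_N\iota_Nf-\iota_NDf\|\to0. \tag{5.6}
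$$

In particular $0\le D\le1$.

We claim that $D$ and $1-D$ are injective. Let $J'$ be the image of a bulk set, with $J$ in its interior. Along the same subsequence we obtain an operator $0\le D'\le1$ on $L^2(J';\mathbb C^2)$, whose compression to $J$ is $D$. If $Df=0$, then $\langle D'f,f\rangle=0$, and so $D'f=0$. On $J'\setminus J$ this says that

$$
\frac a{2\pi i}\int_J\frac{f_a(v)\,dv}{u-v}+(\sigma f)_a(u)=0,\qquad a=\pm1. \tag{5.7}
$$

The left side is analytic in a complex neighborhood of $J'$ slit along $J$, so it vanishes there identically. The second term has no jump across $J$. Hence the Cauchy integral has no jump, and $f=0$. If instead $(1-D)f=0$, then $D'f=f$. This again gives (5.7), and so $f=0$.

Thus $D$ and $1-D$ have dense range. Given $\varepsilon>0$, we can choose a finite rank operator $G$ with $\|(1-D)GD+\sigma\|_1<\varepsilon$. Identify $L^2(J)$ with $L^2(I)\subset L^2(\mathbb R)$ by unfolding, and put

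$$
L=(1-K_N)\,\iota_NG\iota_N^*\,K_N .
$$

Its rank and norm are bounded uniformly in $N$. By (5.6), the compression of $K_N+L$ to $J$ is within $2\varepsilon+o(1)$ of the sine kernel in trace norm. Lemmas 4.1 and 4.2 give

$$
\mathbf P^{\sin}_N(A_N)\le e^{8\varepsilon}-1+o(1)+C(G)\,\mathbf P^V_N(A_N)^{1/2}.
$$

Since $\varepsilon$ is arbitrary, (ii) follows.

*Proof of Theorem* 1.1(iii), (iv). By (3.5) and (4.1), the kernels of $\mathbf P^V_N$ and $\mathbf P^{\sin}_N$ on $B$ differ by at most $C|B|$ in trace norm. So (iii) follows from (4.2).

For (iv), write (3.3) in the variables $\xi=\xi(x)$ and $\xi'=\xi(y)$. It becomes

$$
\frac{\det[A(\xi),\,\hat B(\xi,\xi')A(\xi')]}{\xi-\xi'},
$$

where $\hat B$ is analytic, uniformly bounded, and equal to $I$ on the diagonal. Replacing $\hat B$ by $I$ gives the rescaled Airy kernel. The standard bounds on the Airy function give $|A(\xi)|^2\le C|\xi|^{-1/2}$ for small real $\xi$. By (4.1), the difference of the two kernels on $[-\delta,\delta]$ has trace norm at most $C\sqrt\delta$. Now apply (4.2). Theorem 1.1 is proved. ∎

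## Appendix A. Proof of Lemma 2.1

Toeplitz determinants of a positive symbol, normalized by its geometric mean, increase to their strong Szegő limit [Si, Chapter 6]. Hence, for the CUE and a real Lipschitz function $f$ of mean zero,

$$
\mathbf E\exp\sum_if(u_i)\le\exp\sum_{k\ge1}k|\hat f_k|^2. \tag{A.1}
$$

Let $D$ be a disc of radius $r\le1/4$ centered on the real axis. Let $g_D\ge0$ be its Green function, extended by zero. For a configuration of density $N$ put

$$
G_D(u)=-\sum_ig_D(u,u_i)+N\int g_D(u,v)\,dv .
$$

Let $G_D^*$ be the maximum of $G_D$ over the real points within $r/2$ of the center. It depends only on the points in $D$, and it is invariant under scaling. For the sine process its law depends only on $n=4rN$. We denote a variable with this law by $\Gamma_n$.

For the CUE, $X^C-G_D$ is the centered linear statistic of the function

$$
v\mapsto\log|2\sin\pi(u-v)|+g_D(u,v),
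$$

which is harmonic in $u\in D$. For $u$ within $3r/4$ of the center $u_0$, the derivative of this function is at most $C/(r+\operatorname{dist}(v,u_0))$. So the sum in (A.1) is $O(\log(1/r))$ for it. The supremum of a harmonic function on the half-size disc is bounded by a constant times the mean of its modulus on the circle of radius $3r/4$. Therefore (A.1) and Jensen's inequality give

$$
\mathbf P\Big(\sup_{|u-u_0|\le r/2}|X^C-G_D|>s\Big)\le2\exp\Big(-\frac{cs^2}{\log(1/r)}\Big). \tag{A.2}
$$

We also use two consequences of (4.1) and (4.2).

- The CUE in one disc of radius $r$ is within $Cr^2$ of the sine process.
- Take $k\ge3$ discs of radius $r\le k^{-4}$, centered at the points $(j-\frac12)/k$. The CUE in their union is within $C/k$ of $k$ independent sine processes.

Indeed, a diagonal block of the kernel differs from the sine kernel by $O(r^2)$ in trace norm, and each of the other blocks has trace norm $O(kr)$.

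**LEMMA A.1.** *There are positive constants $C,c,c_0,K_0$ such that, for all $n\ge3$ and $t\ge0$,*

$$
\mathbf P(\Gamma_n>m_n+t)\le Ce^{-ct},\qquad\mathbf P(\Gamma_n>m_n-K_0)\ge c_0 .
$$

*Proof.* Let $\theta=\mathbf P(\Gamma_n>m_n+t)$. Take $k$ large, $N=\lceil nk^4\rceil$, and $k$ discs as above with $r=n/(4N)$.

With probability at least $1-(1-\theta)^k-C/k$, one of the discs has $G_D^*>m_n+t$. By (A.2), there is an absolute constant $C_1$ such that, with probability at least $1-1/k$, we have $|X^C-G_D|\le C_1\log k$ on all the half-size discs. Also $m_N\le m_n+5\log k$. By (A), for $k\ge k_0$ the probability that $\max X^C>m_N+\log k$ is at most $1/4$.

If $t\ge(C_1+6)\log k$, these three events cannot fail to overlap unless $(1-\theta)^k\ge1/2$, for large $k$. Since the first two together imply the third, we must have $(1-\theta)^k\ge1/2$, and so $\theta\le1/k$. This proves the first bound.

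For the second, fix a small $r_0$, and take $N=\lceil n/(4r_0)\rceil$ and $r=n/(4N)\in[r_0/2,r_0]$. By (A) and rotation invariance, there is $K_1$ such that $X^C$ exceeds $m_N-K_1$ on a given interval of length $r$ with probability at least $r/4$. Choose $r_0$ so that $Cr^2\le r/16$, and then $s$ so that the right side of (A.2) is at most $r/16$. Since $m_N\ge m_n$, we obtain $\mathbf P(\Gamma_n>m_n-K_1-s)\ge r/8$. ∎

*Proof of Lemma* 2.1(a). Fix an arc $A$, and take $k$ discs of radius $k^{-4}/4$, so that $n=Nk^{-4}$. At least $k|A|-3$ of their diameters lie in $A$. By Lemma A.1 and (A.2), for large $N$,

$$
\mathbf P\Big(\max_AX^C<m_N-K_0-(C_1+4)\log k\Big)\le(1-c_0)^{k|A|-3}+C/k .
$$

So $\max_AX^C-m_N$ is bounded below in probability. By (B), $\mathcal D$ almost surely charges every open arc containing the closure of $A$. It suffices to apply this to countably many arcs.

*Proof of Lemma* 2.1(b). We use Johansson's change of variables [J1]. Let $\psi$ be a real trigonometric polynomial, and put $\tau(u)=u+\psi(u)/N$. Uniformly in $u$ and $v$,

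$$
\log\frac{\sin\pi(\tau u-\tau v)}{\sin\pi(u-v)}=\frac{a_1(u,v)}N+\frac{a_2(u,v)}{N^2}+O(N^{-3}). \tag{A.3}
$$

Here $a_2$ is smooth, and $a_1=\pi(\psi(u)-\psi(v))\cot\pi(u-v)$ is a symmetric trigonometric polynomial.

The map $\psi\mapsto\int a_1(\cdot,v)\,dv$ multiplies the $k$-th Fourier mode by $i\pi\operatorname{sgn}k$. Given a real trigonometric polynomial $f$ of mean zero, we can therefore choose $\psi$ so that $\int a_1(u,v)\,dv=-f(u)/2$. The mean of $\psi$ remains free.

Substitute $u_i\mapsto\tau u_i$ in the CUE integral. For any bounded $\Phi$,

$$
\mathbf E\big[\Phi(\{u_i\})\,e^{\sum f(u_i)}\big]=\mathbf E\big[\Phi(\{\tau u_i\})\,\omega_N\big].
$$

Here $\log\omega_N$ is $\sum f(\tau u_i)$ plus the sum of (A.3) over all pairs $(u_i,u_j)$, the diagonal terms being the Jacobian.

We have $N^{-1}\sum_{i,j}a_1(u_i,u_j)=-\sum f(u_i)+\mathcal Q/N$, where $\mathcal Q$ is a quadratic form in finitely many traces $\operatorname{Tr}U^k$ with $k\ne0$. Hence $\omega_N$ converges in probability to a constant $c_f$. Since $|\operatorname{Tr}U^k|\le N$, the quantity $|\log\omega_N|$ is bounded by a constant times $1+\sum|\operatorname{Tr}U^k|$, the sum being finite. So $\omega_N$ is uniformly integrable, by (A.1).

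By (A.3), the field of the configuration $\{\tau u_i\}$ at the point $\tau u$ equals $X^C(u)-f(u)/2+o(1)$, uniformly in $u$ and in probability. The determinant is multiplied by $e^{2\pi i\int\psi}+o(1)$.

The triples in the lemma are tight. Let $(\mathcal H,Z,\zeta)$ be a subsequential limit, and let $Z(f)$ be the limit of $\sum f(u_i)$. For integer $l$, and bounded continuous $\Phi$ depending on finitely many values of $\mathcal H$, we obtain

$$
\mathbf E\big[\Phi(\mathcal H)\,\zeta^le^{Z(f)}\big]=c_f\,e^{2\pi il\int\psi}\;\mathbf E\big[\Phi(\mathcal H(e^{-f/2}\,\cdot))\,\zeta^l\big]. \tag{A.4}
$$

The mean of $\psi$ is arbitrary, so the left side vanishes for $l\neq0$. For $l=0$ the right side is determined by (B), with $c_f=\lim\mathbf E e^{\sum f(u_i)}$. Thus the limit law is unique, and $\zeta$ is uniform and independent of $(\mathcal H,Z)$.

Finally, $\mathcal H(e^{-f/2}\,\cdot)$ comes from a Poisson process directed by $e^{-f}\mathcal D$, and this is the measure that (2.1) recovers from it. So (A.4) shows that tilting by $e^{Z(f)}$ does not change the conditional law of $\mathcal H$ given $\mathcal D$. In other words,

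$$
\mathbf E\Big[e^{Z(f)}\,\Phi_1(\mathcal D)\big(\Phi(\mathcal H)-\mathbf E[\Phi(\mathcal H)\mid\mathcal D]\big)\Big]=0
$$

for all $f$ and all bounded $\Phi,\Phi_1$. By uniqueness of Laplace transforms, $\mathcal H$ and $Z$ are conditionally independent given $\mathcal D$. ∎

## Appendix B. Proof of Lemma 2.2

With probability tending to one, all eigenvalues lie in a fixed interval. We may therefore multiply $f_u$ by a fixed smooth cutoff outside this interval.

*Means.* Let $f$ be smooth, compactly supported, and analytic near the endpoints of $\Sigma$. We show that $\mathbf E\Lambda_N(f)$ converges. By (3.1) and (3.2), in the upper half-plane

$$
\mathbf E\Lambda_N\Big(\frac1{z-\cdot}\Big)=(S^{-1}S')_{11}+e^{N\varphi}(S^{-1}S')_{12},
$$

where the last term is present only in the lens. By (RH1), this is bounded on $\{d(z)\ge\delta\}$ and converges for nonreal $z$. The lower half-plane is obtained by conjugation.

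Extend $f$ to a smooth compactly supported function on $\mathbb C$ that is holomorphic near the endpoints. The Cauchy-Pompeiu formula and dominated convergence now give the claim. For the smooth families of functions used below, the convergence is uniform in $u$.

*Variances.* For a Lipschitz function $f$,

$$
\operatorname{Var}\Lambda_N(f)=\frac12\iint(f(x)-f(y))^2K_N(x,y)^2\,dx\,dy .
$$

Put $\Theta=\psi_N^2+\psi_{N-1}^2$. The Christoffel-Darboux formula gives $(x-y)^2K_N(x,y)^2\le C\,\Theta(x)\Theta(y)$. By (RH3), $\Theta\le Cd^{-1/2}e^{-N\operatorname{Re}\varphi}$ on $\mathbb R$. So the part of the integral in which $x$ or $y$ lies outside $\Sigma\cap\{d\ge\delta\}$ is $O(\sqrt\delta)+o(1)$.

On the remaining part use (3.6), (RH1) and (3.4), and then let $\delta\to0$. We obtain

$$
\limsup_N\operatorname{Var}\Lambda_N(f)\le C\iint_{\Sigma^2}(f(x)-f(y))^2\Big(\frac{d(x)+d(y)}{(x-y)^2}+1\Big)\frac{dx\,dy}{\sqrt{d(x)d(y)}}. \tag{B.1}
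$$

For large $k$, take a smooth function $0\le\eta_k\le1$ that equals $1$ outside $\Sigma$ and where $d\le e^{-2k}$. On $\Sigma$ we require that it vanish where $d\ge e^{-k}$, and that it be a function of $\log d$ with slope $O(1/k)$.

The right side of (B.1) tends to zero for $f=\eta_k$. To see this, first consider pairs near the same endpoint, with $d(x)=s$ and $d(y)=ts$. The difference $\eta_k(x)-\eta_k(y)$ is $O(|\log t|/k)$. For given $t$, it vanishes unless $\log s$ lies in an interval of length $k+|\log t|$. So the singular term of (B.1) contributes at most

$$
\frac C{k^2}\int_0^\infty(k+|\log t|)\,\frac{(1+t)\log^2t}{(1-t)^2\sqrt t}\,dt=O(1/k).
$$

All other contributions are $O\big(\int_\Sigma\eta_k^2d^{-1/2}\big)$, which tends to zero. It follows that for $\eta_kf$ in place of $f$, the right side of (B.1) is $o(1)\|f\|_{C^1}^2$ as $k\to\infty$.

Apply this to $f_u$ and to $\partial_uf_u$, and use the Sobolev inequality in $u$. We obtain

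$$
\lim_{k\to\infty}\limsup_N\mathbf E\sup_{u\in J_0}\big|\Lambda_N(\eta_kf_u)-\mathbf E\Lambda_N(\eta_kf_u)\big|^2=0 .
$$

Near the endpoints $\eta_kf_u(y)=\log|x-y|$ is analytic. So $b(u)=\lim\mathbf E\Lambda_N(\eta_kf_u)$ exists, uniformly in $u$. The lemma follows with $\kappa=1-\eta_k$ and $k$ large. ∎

## Appendix C. Proof of Lemma 2.3

We start from the classical identity

$$
\mathbf E\prod_i|z-\lambda_i|^2=h_N\sum_{n=0}^N\frac{|P_n(z)|^2}{h_n}=|P_N(z)|^2+\frac{h_N}{h_{N-1}}\,\frac{\operatorname{Im}\big(P_N(z)\overline{P_{N-1}(z)}\big)}{\operatorname{Im}z}.
$$

Together with (RH3) it gives, for bounded nonreal $z$,

$$
\mathbf E\,e^{X_N(z)}\le\big(\mathbf E\,e^{2X_N(z)}\big)^{1/2}\le C\,d(z)^{-1/4}\,|\operatorname{Im}z|^{-1/2}. \tag{C.1}
$$

Let $\Omega$ be a small domain, symmetric about the real axis. Let $g_\Omega$ be its Green function and $\omega_x$ its harmonic measure. The Poisson-Jensen formula reads

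$$
X_N(x)=\int_{\partial\Omega}X_N\,d\omega_x-\sum_ig_\Omega(x,\lambda_i)+N\int g_\Omega(x,y)\,d\mu(y). \tag{C.2}
$$

We shall use domains that are uniformly comparable to discs of radius $s$, with $d(z)\asymp s$ on the boundary. We take $x$ at distance at least $cs$ from $\partial\Omega$. Then $d\omega_x\le C|dz|/s$, and Jensen's inequality gives

$$
\sup_x\exp\int X_N\,d\omega_x\le\frac Cs\int_{\partial\Omega}e^{X_N}|dz| .
$$

By (C.1), the right side has expectation at most $Cs^{-3/4}$. Hence

$$
\mathbf P\Big(\sup_x\int X_N\,d\omega_x>\log\frac1s\Big)\le Cs^{1/4}. \tag{C.3}
$$

Put $s_*=N^{-2/3}(\log N)^{1/2}$. First let $\Omega$ be the disc of radius $2s_*$ about an endpoint. The last term of (C.2) is $O(Ns_*^{3/2})=o(\log N)$. So, with probability tending to one, $X_N(x)\le(\frac23+o(1))\log N$ wherever $d(x)\le s_*$.

Next let $s=2^{-j}$ with $s_*\le s\le2\delta$. The set $\{x\in\Sigma:s/2\le d(x)\le s\}$ is covered by a bounded number of intervals $F^{-1}([u_0-r/2,u_0+r/2])$. Here $u_0=F(x_0)$, and $r\asymp s^{3/2}$ is as in Proposition 3.1(b).

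Let $D$ be the disc of radius $r$ about $u_0$, and take $\Omega=F^{-1}(D)$. By conformal invariance, the last two terms of (C.2) add up to $G_D(F(x))$, computed from the unfolded eigenvalues. Their kernel is of type $n=4rN$, and $n\ge c(\log N)^{3/4}$.

Apply (5.2), with the sine projection, to the event $G_D^*>m_n+t$, where $t=\frac14\log(1/s)$. Take $p=\lceil C_2\log t\rceil$ with $C_2$ large. Since $t\le\log N$, we have $p\le n/2$ for large $N$. By Lemma A.1,

$$
\mathbf P(G_D^*>m_n+t)\le Ce^{-cp}+Ce^{Cp^2}e^{-ct/2}\le Cj^{-2}. \tag{C.4}
$$

Moreover, $N/n\asymp s^{-3/2}$ implies

$$
m_n\le m_N-\tfrac32\log(1/s)+O(\log\log(1/s)).
$$

Outside the events in (C.3) and (C.4), and for small $\delta$, we therefore have $X_N\le m_N-\frac18\log(1/s)$ on this part of $\Sigma$.

The total probability of the exceptional events is at most

$$
C\sum_{2^{-j}\le2\delta}\big(2^{-j/4}+j^{-2}\big),
$$

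which tends to zero with $\delta$. Lemma 2.3 is proved. ∎

## References

[ABB] L.-P. Arguin, D. Belius and P. Bourgade, Maximum of the characteristic polynomial of random unitary matrices, *Comm. Math. Phys.* 349 (2017).

[BFG] F. Bekerman, A. Figalli and A. Guionnet, Transport maps for β-matrix models and universality, *Comm. Math. Phys.* 338 (2015).

[BB] G. Ben Arous and P. Bourgade, Extreme gaps between eigenvalues of random matrices, *Ann. Probab.* 41 (2013).

[BI] P. Bleher and A. Its, Semiclassical asymptotics of orthogonal polynomials, Riemann-Hilbert problem, and universality in the matrix model, *Ann. of Math.* 150 (1999).

[BEY] P. Bourgade, L. Erdős and H.-T. Yau, Universality of general β-ensembles, *Duke Math. J.* 163 (2014).

[BLZ] P. Bourgade, P. Lopatto and O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, *Geom. Funct. Anal.* 35 (2025).

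[Ch] C. Charlier, Largest gaps between bulk eigenvalues of unitary-invariant random Hermitian matrices, arXiv:2602.07524.

[CMN] R. Chhaibi, T. Madaule and J. Najnudel, On the maximum of the CβE field, *Duke Math. J.* 167 (2018).

[CFLW] T. Claeys, B. Fahs, G. Lambert and C. Webb, How much can the eigenvalues of a random Hermitian matrix fluctuate?, *Duke Math. J.* 170 (2021).

[DKMVZ] P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, *Comm. Pure Appl. Math.* 52 (1999).

[FIK] A. Fokas, A. Its and A. Kitaev, The isomonodromy approach to matrix models in 2D quantum gravity, *Comm. Math. Phys.* 147 (1992).

[FHK] Y. Fyodorov, G. Hiary and J. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, *Phys. Rev. Lett.* 108 (2012).

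[FS] Y. Fyodorov and N. Simm, On the distribution of the maximum value of the characteristic polynomial of GUE random matrices, *Nonlinearity* 29 (2016).

[J1] K. Johansson, On Szegő's asymptotic formula for Toeplitz determinants and generalizations, *Bull. Sci. Math.* 112 (1988).

[J2] K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, *Duke Math. J.* 91 (1998).

[La] G. Lambert, Mesoscopic fluctuations for unitary invariant ensembles, *Electron. J. Probab.* 23 (2018).

[LNPZ] G. Lambert, J. Najnudel, E. Paquette and O. Zeitouni, The mass of the critical CβE chaos, arXiv:2611.38764.

[LP] G. Lambert and E. Paquette, The law of large numbers for the maximum of almost Gaussian log-correlated fields coming from random matrices, *Probab. Theory Related Fields* 173 (2019).

[MM] E. Meckes and M. Meckes, Self-similarity in the circular unitary ensemble, *Discrete Anal.* (2016).

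[PZ] E. Paquette and O. Zeitouni, The extremal landscape for the CβE ensemble, *Forum Math. Sigma* 13 (2025).

[PS] L. Pastur and M. Shcherbina, Universality of the local eigenvalue statistics for a class of unitary invariant random matrix ensembles, *J. Stat. Phys.* 86 (1997).

[PoS] R. Powers and E. Størmer, Free states of the canonical anticommutation relations, *Comm. Math. Phys.* 16 (1970).

[Sh] M. Shcherbina, Change of variables as a method to study general β-models: bulk universality, *J. Math. Phys.* 55 (2014).

[Si] B. Simon, *Orthogonal Polynomials on the Unit Circle, Part 1*, Amer. Math. Soc., 2005.

[W] J. L. Walsh, *Interpolation and Approximation by Rational Functions in the Complex Domain*, Amer. Math. Soc., 5th ed., 1969.
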